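\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,bbm}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathbbm{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title{Universality of the KPZ fixed point for the Katz--Lebowitz--Spohn lattice gas\\ with arbitrary interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
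We consider the one-dimensional Katz--Lebowitz--Spohn lattice gas with fixed rates and a non-zero nearest-neighbor interaction of either sign and any strength. We show that its stationary height function converges to the KPZ fixed point at every density where the current has non-zero curvature. This gives the Baik--Rains distribution, and the GOE Tracy--Widom distribution for initial data conditioned to be flat. The stationary measure is not a product measure, and no exact solution, monotonicity or small parameter is assumed.
\end{abstract}

\section{Introduction}
We consider the Katz--Lebowitz--Spohn (KLS) lattice gas on $\Z$ in continuous time~\cite{KLS84}, the standard model of driven particles that interact beyond exclusion. In its totally asymmetric form~\cite{HKPS01} the moves and their rates are
\begin{equation}\label{eqKLS}
0100\xrightarrow{1+\mathsf d}0010,\quad 1100\xrightarrow{1+\mathsf e}1010,\quad 0101\xrightarrow{1-\mathsf e}0011,\quad 1101\xrightarrow{1-\mathsf d}1011,
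\end{equation}
with $|\mathsf d|,|\mathsf e|<1$. The stationary measures are those of an Ising chain, with weight $w=(1-\mathsf e)/(1+\mathsf e)$ for each pair of adjacent particles. Let $\eta_i(t)$ be the occupation variables and $J(t)$ the net number of jumps from $0$ to $1$ up to time $t$. We study the height function
\begin{equation}
H(i,t)=J(t)-\sum_{0<l\leq i}\eta_l(t),
\end{equation}
with the usual sign convention for $i<0$.

Let $j(\rho)$ be the stationary current at density $\rho$ and $\chi$ the compressibility. Kardar--Parisi--Zhang (KPZ) scaling theory~\cite{KMH92,PS02} predicts that, if $\lambda=|j''(\rho)|/2$ is not zero, the fluctuations of $H$ depend on the rates only through $\chi$, $\lambda$ and the sign of $j''$. For the totally asymmetric simple exclusion process (TASEP) this is well understood. Stationary data give the Baik--Rains distribution~\cite{BR00,FS06}. Ferrari and Occelli~\cite{FO18} proved that flat data give the GOE Tracy--Widom distribution at every density, by showing convergence to the variational problem
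\begin{equation}\label{eqVar}
\max_{v\in\R}\{{\cal A}_2(v)-(v-u)^2+{\cal R}(v)\}.
\end{equation}
Here ${\cal A}_2$ is the Airy$_2$ process and ${\cal R}$ is the rescaled initial profile. The full space-time limit is the KPZ fixed point~\cite{MQR21}. Convergence to it was extended to the partially asymmetric exclusion process and the stochastic six-vertex model, at all densities, in~\cite{ACH24}. All these results rest on exact solvability.

Much less is available without it. If the asymmetry tends to zero with the observation scale, gradient lattice gases lead to the KPZ equation~\cite{GJ14,GJS15}. At fixed asymmetry, Quastel and Valk\'o~\cite{QV13} proved superdiffusivity for lattice gases with Bernoulli stationary measures, with upper and lower bounds of different order. Quastel and Sarkar~\cite{QS23} introduced a comparison with TASEP through energy estimates. It gives the KPZ fixed point for certain non-integrable perturbations of TASEP, and Dauvergne and Zhang~\cite{DZ24} upgraded this to the directed landscape. That comparison needs the model to have the stationary measures and the quadratic current of TASEP. The KLS model has neither, and its current need not even be concave. We know of no earlier KPZ limit theorem for it at fixed rates.

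In this paper we prove the prediction for all $\mathsf e\neq0$, all $\mathsf d$, and the partially asymmetric versions of the model. In the stationary state, whenever $j''(\rho)\neq0$,
\begin{equation}\label{eqBR}
\lim_{t\to\infty}\Pb\left(\operatorname{sgn}(j'')\,\frac{H(j't,t)-(j-\rho j')t}{(\chi^2\lambda t)^{1/3}}\leq s\right)=F_{\rm BR}(s),
\end{equation}
where $F_{\rm BR}$ is the Baik--Rains distribution function. More generally, the height at finitely many times converges to the KPZ fixed point (Theorem~\ref{ThmKLS}). Conditioning the initial data then gives (\ref{eqVar}) and the GOE Tracy--Widom distribution (Corollary~\ref{CorGOE}). We do not treat deterministic initial data, or interactions of longer range.

The proof has three parts. First we add a reversible dynamics of strength $\nu$. This changes neither the stationary measures nor the current, and for large fixed $\nu$ it makes the process monotone. When the particles attract each other, this requires jumps beyond the nearest neighbor.

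Second, for the monotone process we follow the maximum of the height plus an independent random walk. If the walk has the stationary law of the model, an exact computation shows that the mean of this maximum, after centering, cannot increase. If the maximum is smoothed on the macroscopic scale, its mean changes by a non-negative Dirichlet form. The two statements force this form to vanish in the limit. The same form bounds the error in an approximate duality with a weakly asymmetric exclusion process. TASEP satisfies the same duality, so the two models have the same limit.

Third, characteristic functions of the height are bounded analytic functions of $\nu$ on a half-plane containing $0$. Vitali's theorem therefore removes the added dynamics.

Several tools are borrowed. Bounding increments by those of two nearby stationary processes comes from~\cite{CP15,FO18}. Identity (\ref{eqEJS}) is of the type found by Rains and by Emrah, Janjigian and Sepp\"al\"ainen~\cite{Ra00,EJS20}, see also~\cite{LS22}. The dual process uses G\"artner's transform~\cite{Ga88}. The replacement of local functions follows the multiscale method of~\cite{GJ14,GJS17}. Geometric jumps compatible with an Ising measure appear in the generalized TASEP of~\cite{DPPP12}. Interpolating in time between two evolutions is also central in~\cite{QS23,DZ24}. The results taken from exactly solvable models are listed in Appendix~\ref{AppKnown}.

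\bigskip
\emph{Outline}. Section~\ref{SectMain} defines the model and states the results. Section~\ref{SectMono} proves convergence for the monotone process. Section~\ref{SectVitali} removes the added dynamics.

\section{Main results}\label{SectMain}

\subsection{The KLS model and its gaps}\label{SectModel}
Fix $w>0$ with $w\neq1$. For $s,s'\in\{0,1\}$, a block $(s,1,0,s')$ turns into $(s,0,1,s')$ at rate $r_{ss'}\geq0$, and the opposite move has rate $l_{ss'}\geq 0$. Set $d_{ss'}=r_{ss'}-w^{s'-s}l_{ss'}$.

\noindent\textbf{Assumption A:} $d_{01}=w\,d_{10}$ and $d_{00}+d_{11}=d_{01}+d_{10}$. Equivalently, $d_{ss'}=\alpha_1w^{-s}+\alpha_2w^{s'}$ for some $\alpha_1,\alpha_2\in\R$.

\noindent\textbf{Assumption B:} $r_{ss'}+l_{ss'}>0$ for all $s,s'$.

Both hold for (\ref{eqKLS}) with $\mathsf e\ne0$. Let $\pi_\rho$ be the translation invariant Gibbs measure with weight $w^{\sum_i\eta_i\eta_{i+1}}$ and density $\rho\in(0,1)$. Assumption~A makes it stationary~\cite{KLS84}. We set $\chi=\sum_i\operatorname{Cov}(\eta_0,\eta_i)$ and $j(\rho)=\E J(1)$.

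Label the particle positions increasingly by $X_k$, $k\in\Z$. Put $x_k=X_k-k$, so that $g_k=x_k-x_{k-1}\geq0$ is the gap behind particle $k$. Define
\[
\mu(-1)=0,\quad\mu(0)=w,\quad\mu(n)=1\ (n\geq1),\qquad N(\zeta)=\sum_{n\geq0}\mu(n)\zeta^n .
\]
For $\zeta\in(0,1)$ let $\Pb_\zeta$ be the law under which $x_0=0$ and the gaps are i.i.d.\ with probabilities $\mu(n)\zeta^n/N(\zeta)$. This is an Ising measure seen from a particle. Put
\[
\omega_k(x)=\mu(g_k)\mu(g_{k+1}),\qquad\gamma(n)=\mu(n-1)/\mu(n),
\]
and note that $\E_\zeta\gamma(g_0)=\zeta$.

Write $x+1_k$ for $x$ with particle $k$ moved one step to the right. Let $\nabla_kG(x)=G(x+1_k)-G(x)$ if $g_{k+1}\geq1$, and $\nabla_kG(x)=0$ otherwise. For a function $\xi$ that vanishes when $g_{k+1}=0$, set
\begin{equation}
\dv_k\xi(x)=\Id_{\{g_k\geq1\}}\frac{\omega_k(x-1_k)}{\omega_k(x)}\,\xi(x-1_k)-\xi(x).
\end{equation}
We call a dynamics \emph{reversible} if the jumps of each particle $k$ satisfy detailed balance for $\omega_k$. By Assumption~A the generator is
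\begin{equation}\label{eqGen}
L=\alpha_1A^{(1)}+\alpha_2A^{(2)}+L^{\rm rev},\qquad A^{(i)}=\sum_ka^{(i)}_k\nabla_k,
\end{equation}
where $a^{(1)}_k=\Id_{\{g_{k+1}\geq1\}}/\omega_k$, $a^{(2)}_k=\gamma(g_{k+1})$, and $L^{\rm rev}$ is the reversible generator with left rates $l_{ss'}$. A direct check gives
\begin{equation}\label{eqDiv}
\dv_ka^{(1)}_k=w^{-1}\big(\Id_{\{g_{k+1}=0\}}-\Id_{\{g_k=0\}}\big),\qquad \dv_ka^{(2)}_k=\gamma(g_k)-\gamma(g_{k+1}).
\end{equation}
So for particle $k$ the incoming rate minus the outgoing rate is $\psi(g_k)-\psi(g_{k+1})$, with $\psi=\alpha_2\gamma-\alpha_1w^{-1}\Id_{\{0\}}$. Hence $\Pb_\zeta$ is stationary for the gaps. The mean gap and the mean velocity of a particle are
\begin{equation}\label{eqV}
m(\zeta)=\frac{\zeta N'(\zeta)}{N(\zeta)},\qquad V(\zeta)=\frac{\alpha_1\zeta}{(w+(1-w)\zeta)^2}+\alpha_2\zeta=\zeta\frac{d}{d\zeta}\E_\zeta\psi .
\end{equation}

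Fix $\rho$ and let $z$ solve $1+m(z)=1/\rho$. Write $m=m(z)$ and $V=V(z)$, and let $\sigma^2$ be the variance of a gap. Let $V',V''$ be the derivatives of the velocity with respect to the mean gap at $\zeta=z$. Then
\begin{equation}\label{eqDict}
j=\rho V,\qquad V'=j-\rho j',\qquad V''=\rho^3j'',\qquad\chi=\rho^3\sigma^2 .
\end{equation}
The current is an algebraic function of $\rho$ that vanishes at $0$ and $1$. Unless it is identically zero, $j''$ thus has only finitely many zeros.

\subsection{Universality for the particle positions}
Assume $V''>0$. For large $T$ set $\lambda_*=V''/2$ and $\e=(\sigma^4\lambda_*T)^{-1/3}$. Define $h_\tau(k)=x_k(\tau)-mk$ and\footnote{We interpolate linearly in space and omit integer parts.}
\begin{equation}\label{eqResc}
\fh_t(u)=\e\left(h_{Tt}\big(-V'Tt+2\sigma^{-2}\e^{-2}u\big)-VTt\right).
\end{equation}
Let ${\cal L}$ be the directed landscape~\cite{DOV22}. The KPZ fixed point started from an independent function $\fh^*_0$ is
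\begin{equation}\label{eqFP}
\fh^*_t(u)=\sup_{v\in\R}\{\fh^*_0(v)+{\cal L}(v,0;u,t)\}.
\end{equation}
We write $\cB$ for a two-sided Brownian motion with $\E\cB(u)^2=2|u|$. Convergence to $\fh^*$ will mean joint convergence in law, for any finite set of times $t\geq0$, in ${\cal C}(\R)$ with the topology of uniform convergence on compact sets.

\begin{thm}\label{ThmMain}
Under Assumptions~A and~B, let $V''>0$ and start from $\Pb_z$. As $T\to\infty$, $\fh$ converges to the KPZ fixed point started from $\cB$.
\end{thm}

We first prove this for a modified generator. Put $\kappa=w/(1+w)$ and define two dynamics by their right jumps. The left jumps are the mirror images.
\begin{itemize}
\item Under $B^{(1)}$, particle $k$ moves one step at rate $(1+\Id_{\{g_k\geq1\}})(1+\Id_{\{g_{k+1}\geq2\}})\,a_k^{(1)}$.
\item Under $B^{(2)}$, the total rate at which particle $k$ moves by at least $i\geq1$ steps is $\kappa^{\,i-\Id_{\{g_k=0\}}}\Id_{\{i\leq g_{k+1}\}}$.
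\end{itemize}
Both are reversible. For $B^{(2)}$ this follows from $w(1-\kappa)=\kappa$. Set $B=B^{(1)}+5(1+w)B^{(2)}$. Adding a multiple of $B$ to $L$ changes neither $\psi$ nor $V$.

\begin{thm}\label{ThmMono}
There is a finite $\nu_0$ such that the conclusion of Theorem~\ref{ThmMain} holds for the generator $L+\nu B$, for every fixed $\nu\geq\nu_0$.
\end{thm}

\subsection{Universality for the KLS height function}
Suppose $j''(\rho)\neq0$ and let $\lambda=|j''(\rho)|/2$. Define
\begin{equation}\label{eqRescH}
\mathfrak H_t(u)=\operatorname{sgn}(j'')\,\frac{H(i,Tt)+\rho i-jTt}{(\chi^2\lambda T)^{1/3}},\qquad i=j'Tt+2(\chi\lambda^2T^2)^{1/3}u .
\end{equation}

\begin{thm}\label{ThmKLS}
Under Assumptions~A and~B, let $j''(\rho)\neq0$ and start from $\pi_\rho$. As $T\to\infty$, $\mathfrak H$ converges to the KPZ fixed point started from $\cB$. In particular (\ref{eqBR}) holds.
\end{thm}
\begin{proof}
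Reflecting space preserves both assumptions, changes the sign of $j$, and replaces $H(i,t)$ by $-H(-i,t)$. The limit is reflection symmetric, so we may take $j''>0$.

Choose the labels so that $X_0(0)\leq0<X_1(0)$. The gaps then have density $\rho(1+g_1)$ with respect to $\Pb_z$. Shift the labels by an independent uniform element of $\{1,\dots,\ell\}$. The density becomes an average of $\ell$ i.i.d.\ terms, which tends to $1$ in $L^1$ as $\ell\to\infty$. Bounded shifts of labels and positions do not affect the limit of $\fh$. So Theorem~\ref{ThmMain} also holds under $\pi_\rho$.

For $k=-H(i,\tau)$ we have $X_k(\tau)\leq i<X_{k+1}(\tau)$, and $X_k=h(k)+k/\rho$. Thus
\begin{equation}\label{eqInv}
H(i,\tau)+\rho i-j\tau=\rho\,\big(h_\tau(k)-V\tau\big)+\Or(g_{k+1}).
\end{equation}
By (\ref{eqDict}), $\rho/\e=(\chi^2\lambda T)^{1/3}$ and $\sigma^{-2}\e^{-2}=\rho(\chi\lambda^2T^2)^{1/3}$. If one of $\fh_t$ and $\mathfrak H_t$ is tight in ${\cal C}(\R)$, then the label $k$ corresponds in (\ref{eqResc}) to the position $u+\Or(\e)$, and $\e g_{k+1}\to0$, locally uniformly in probability. Hence $\mathfrak H_t-\fh_t\to0$ in the same sense.
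\end{proof}

\begin{cor}\label{CorGOE}
In the setting of Theorem~\ref{ThmKLS}, let ${\cal R}$ be continuous, of at most linear growth, with ${\cal R}(0)=0$. Let $E_\delta$ be the event that $|\mathfrak H_0(v)-{\cal R}(v)|\leq\delta$ for all $|v|\leq1/\delta$. Conditionally on $E_\delta$, the variable $\mathfrak H_1(u)$ converges in law to (\ref{eqVar}) as $T\to\infty$ and then $\delta\to0$. For ${\cal R}=0$,
\begin{equation}
\lim_{\delta\to0}\lim_{T\to\infty}\Pb\big(\mathfrak H_1(u)\leq s\mid E_\delta\big)=F_{\rm GOE}(2^{2/3}s).
\end{equation}
\end{cor}
\begin{proof}
For $\cB$, the event $E_\delta$ has positive probability and a null boundary. So the limit in $T$ is (\ref{eqFP}) started from $\cB$ conditioned on $E_\delta$. As $\delta\to0$ this initial condition tends to ${\cal R}$ locally uniformly, with a tight linear bound. Now apply Proposition~\ref{PropKnown}(a) and (c).
\end{proof}

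\section{The monotone process and proof of Theorem~\ref{ThmMono}}\label{SectMono}
We treat two models at once. The generator $\cG$ is either $L+\nu B$ with $\nu$ large, or that of TASEP with jumps to the left at rate $c_0$. All formulas of Section~\ref{SectModel} hold for this TASEP, with $w=1$, $\alpha_1=-c_0$ and $\alpha_2=0$. It has $\sigma^2=m(1+m)$ and $\lambda_*=c_0/(1+m)^3$. We choose its density and $c_0$ so that \emph{the two models have the same $\sigma$ and $\lambda_*$}.

Let $\cG^*$ be the generator with the time-reversed rates. The semigroups are $P_\tau$ and $P^*_\tau$. The constants $c,C>0$ never depend on $T$.

\subsection{Monotonicity}
\begin{lem}\label{LemMono}
For $\nu$ large, each of $\cG$ and $\cG^*$ has a graphical construction that preserves both the coordinatewise order of positions and the coordinatewise order of gaps.
\end{lem}
\begin{proof}
Let $q_i(g,g')$ be the rate of right jumps of length at least $i$ when the gaps behind and ahead are $g$ and $g'$. We claim that, for all $i\geq1$:
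\begin{enumerate}
\item[(i)] $q_i(g,g')$ is non-increasing in $g$ and non-decreasing in $g'$;
\item[(ii)] $q_{i+1}(g,g'+1)\leq q_i(g+1,g')$.
\end{enumerate}
Both are clear for TASEP and for $B^{(2)}$. Nearest-neighbor moves only add to $q_1$, so they preserve (ii). The rates of $L$ and $L^*$ can violate (i) only when $g$ goes from $0$ to $1$, or $g'$ from $1$ to $2$. For $B$, the first change lowers $q_1$ by at least $1$, and the second raises it by at least $\min\{2,1/w\}$. So (i) holds for large $\nu$. The same is true for left jumps.

Give each particle a Poisson clock whose rate is twice the maximal total jump rate. By (i), (ii) and their mirror images, the law of the position after a ring is stochastically increasing in each of $x_{k-1},x_k,x_{k+1}$. We update with its quantile function at an independent uniform variable. This preserves the order of positions.

The update also commutes with translations. Given two configurations with ordered gaps, align them at particle $k-1$ to compare the new $g_k$, and at particle $k+1$ to compare the new $g_{k+1}$. This shows that the gaps stay ordered.
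\end{proof}

\subsection{Two-sided initial data}
For $z_-\geq z_+$ close to $z$, let $\Pb_{z_-,z_+}$ be the law with $x_0=0$ and independent gaps, with parameter $z_-$ for $k\leq0$ and $z_+$ for $k\geq1$. Let $\fm$ be the $\sigma$-finite measure obtained by translating this law by each $i\in\Z$, with weight $(z_+/z_-)^i$.

Moving particle $k$ changes the $\fm$-weight by the ratio of the values of $\omega_k$, also for $k=0$. So reversible generators are symmetric for $\fm$, and
\begin{equation}\label{eqIBP}
\int G\,\dv_k\xi\,d\fm=\int\xi\,\nabla_kG\,d\fm .
\end{equation}
By independence of the gaps, for $f\in L^1(\fm)$ and bounded $\phi$,
\begin{equation}\label{eqRL}
\lim_{k\to\pm\infty}\int f\,\phi(g_k)\,d\fm=\E_{z_\pm}\phi\int f\,d\fm .
\end{equation}

\begin{lem}\label{LemDual}
Let $\mathsf c=\int_{z_+}^{z_-}V(\zeta)\,d\zeta/\zeta$. For all measurable $f,G\geq0$,
\begin{equation}\label{eqDual}
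\int f\,P_\tau G\,d\fm=e^{\mathsf c\tau}\int G\,P^*_\tau f\,d\fm .
\end{equation}
\end{lem}
\begin{proof}
Let $\cG_k$ be the part of $\cG$ that moves particle $k$. By (\ref{eqDiv}),
\[
\int f\,\cG_kG\,d\fm=\int G\,\big[\cG_k^*f+(\psi(g_k)-\psi(g_{k+1}))f\big]\,d\fm .
\]
Sum over $k$ and use (\ref{eqRL}) and (\ref{eqV}). This gives $\int f\,\cG G\,d\fm=\int G\,(\cG^*+\mathsf c)f\,d\fm$ for bounded integrable $f,G$ such that $\sum_k|\cG_kG|$ and $\sum_k|\cG_k^*f|$ are bounded.

Take bounded $f,G$ that depend on finitely many coordinates and have finite support in $x_0$. Their evolutions belong to the class above, since influence spreads at finite speed in the labels and displacements have exponential moments. Hence $e^{\mathsf cs}\int P^*_sf\,P_{\tau-s}G\,d\fm$ does not depend on $s$. The general case follows by monotone classes.
\end{proof}

Take $f=1$ and $G=\Id_{\{x_k=0\}}$. Under $\Pb_{z_-,z_+}$ we obtain
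\begin{equation}\label{eqEJS}
\E\big[(z_-/z_+)^{h_\tau(k)}\big]=\exp\int_{z_+}^{z_-}\big[k\,(m(\zeta)-m)+\tau V(\zeta)\big]\frac{d\zeta}{\zeta}.
\end{equation}

From now on fix $a>0$ and put $z_\pm=ze^{\mp a\e}$. The \emph{wedge process} starts from the probability measure proportional to $\Id_{\{x_0\geq0\}}\fm$. Its rescaled initial condition converges to $\cB(u)-2a|u|$ plus an independent ${\rm Exp}(2a)$ variable.

A \emph{weight up to time $s$} is a product $A=\prod_iA_i(\fh_{t_i})$ with $t_i\leq s$. Each $A_i$ is a continuous, increasing, $[0,1]$-valued function of finitely many heights. By Lemmas~\ref{LemMono} and~\ref{LemDual}, for $\tau\geq Ts$,
\begin{equation}\label{eqDensity}
\E\big[A\,G(x(\tau))\big]=\int f_\tau\,G\,d\fm,\qquad\text{with }f_\tau\geq0\text{ increasing}.
\end{equation}
By (\ref{eqDiv}), (\ref{eqIBP}) and (\ref{eqRL}), $\sum_k\int a_k^{(2)}\nabla_kf_\tau\,d\fm=(z_--z_+)\,\E A$. All the terms are non-negative, so
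\begin{equation}\label{eqL1}
\sum_k\int\nabla_kf_\tau\,d\fm\leq C\e .
\end{equation}
By Lemma~\ref{LemMono}, the gaps of the wedge process lie between those of two stationary processes, with parameters $z_+$ and $z_-$. We call this the \emph{sandwich}.

\begin{lem}\label{LemEnvelope}
Fix $t\geq0$. For the wedge process there is a random $Y\geq1$, with all moments bounded uniformly in $T$, such that for all $u$ and all $|u-u'|\leq1$,
\begin{equation}\label{eqEnv}
\begin{gathered}
\fh_t(u)\leq Y-c|u|,\qquad|\fh_t(u)-\fh_t(0)|\leq Y+C|u|,\\
|\fh_t(u)-\fh_t(u')|\leq Y(1+|u|)^{1/4}|u-u'|^{1/4}.
\end{gathered}
\end{equation}
\end{lem}
\begin{proof}
The last two bounds follow from the sandwich and Kolmogorov's criterion. After subtracting $x_0(0)$, the wedge process lies below the process started from $\Pb_{z,z_+}$, and also below the one started from $\Pb_{z_-,z}$. Apply (\ref{eqEJS}) to the first for $u\geq0$ and to the second for $u\leq0$, and expand $V$ to first order in $m$. Since $\E e^{a\e x_0(0)}\leq C$, we get $\E e^{a\fh_t(u)}\leq Ce^{-c|u|}$. A union bound over integer $u$, together with the third bound, gives the first.
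\end{proof}

Let $\varphi$ be an independent two-sided random walk with steps $\pm\sigma$. Let $\fp$ be its rescaled version, in the same frame as $\fh_t$ and with $\fp(0)=0$. It converges to $\cB$. For $b\geq1$ put $\beta=b\e$ and $n=\e^{-6}$. Define the maximum and its smoothed version by
\begin{equation}
M(\fh_t,\fp)=\sup_u\{\fh_t(u)+\fp(u)\},\qquad
M_b(\fh_t,\fp)=\frac1b\log\Big(\e^2\sum_ue^{b(\fh_t(u)+\fp(u))}\Big).
\end{equation}
The sum runs over the positions $u$ of the labels $|k|\leq n$.

After enlarging $Y$, the walk $\fp$ obeys the third bound of (\ref{eqEnv}) and $|\fp(u)|\leq Y+c|u|/2$. With $R=C(Y+|\fh_t(0)|)$ we then have
\begin{align}
\fh_t(u)+\fp(u)&\leq\fh_t(0)-c'|u|\quad\text{for }|u|\geq R,\label{eqLoc}\\
M(\fh_t,\fp)&\leq CY+c'\,\fh_t(0),\label{eqMzero}\\
\E|M_b-M|&\leq Cb^{-1}\log\big(b\,(2+\E|\fh_t(0)|)\big)+o(1),\label{eqSoft}
\end{align}
where $c'>0$ and $C$ do not depend on $b$.

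The first inequality is immediate. The second is a convex combination of the first two bounds in (\ref{eqEnv}). For the third, (\ref{eqLoc}) gives $M_b\leq M+b^{-1}\log(CR)$. The modulus of continuity gives an interval of length $(bR)^{-C}$ next to the maximizer on which $\fh_t+\fp\geq M-1/b$. Jensen's inequality concludes. The $o(1)$ accounts for the event $R>\e^{-3}$, which is negligible because $\fh_t(0)$ is $\Or(\e^{-2})$ in every $L^p$.

\subsection{The mean of the maximum cannot increase}
Let $y$ have law $\Pb_z$ and set
\begin{equation}
\Gamma(x)=\E\max_{k\in\Z}(x_k-y_k).
\end{equation}
Call $x$ \emph{confined} if $x_k/k$ has a limit in $(0,m)$ as $k\to+\infty$ and a limit in $(m,\infty)$ as $k\to-\infty$. For such $x$, and $g_{k+1}\geq1$, the gradient $\nabla_k\Gamma(x)$ is the probability that $k$ is a maximizer. These probabilities are summable. The next lemma is where the Ising form of the measure is used.

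\begin{lem}\label{LemStream}
For $i=1,2$ there are functions $0\leq\xi_k^{(i)}\leq C\,\nabla_k\Gamma$ such that, on confined configurations,
\begin{equation}\label{eqStream}
A^{(i)}\Gamma=\E_za_0^{(i)}-\sum_k\dv_k\xi_k^{(i)} .
\end{equation}
If $w=1$, then $\xi^{(1)}_k=\nabla_k\Gamma$.
\end{lem}
\begin{proof}
\emph{The case $i=1$.} Let $\fn$ be the sum over $l\in\Z$ of the laws of $y+l$. The probability that $k$ is a maximizer equals $\fn(\phi\geq x,\ \phi_k=x_k)$.

Let $y$ evolve by the mirror image of $A^{(1)}$. This preserves the law of the gaps and has mean velocity $-\E_za_0^{(1)}$. Lowering $y_k$ raises the maximum by one exactly when $k$ is a maximizer. Apply stationarity to the maximum over a finite window and let the window grow. We get
\begin{equation}\label{eqSumRule}
\sum_kb_k(x)=\E_za_0^{(1)},\qquad b_k(x)=\int\Id_{\{\phi\geq x,\ \phi_k=x_k\}}\frac{\Id_{\{\phi_k>\phi_{k-1}\}}}{\omega_k(\phi)}\,\fn(d\phi).
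\end{equation}

Fix $k$. The measure $\fn$ is the product of $\omega_k(\phi)$, counting measure in $\phi_k\in[\phi_{k-1},\phi_{k+1}]$, and a measure $\fn_k$ on the other coordinates. Fix those coordinates with $\phi_l\geq x_l$ for all $l\neq k$. Write $p=\phi_{k-1}$, $q=x_{k+1}$ and $r=x_k=\phi_k$. Then $\omega_k(x)\,[a_k^{(1)}\nabla_k\Gamma-b_k](x)$ is the $\fn_k$-integral of
\[
\Id_{\{p\leq r\leq q\}}\big[\omega_k(\phi)\Id_{\{r<q\}}-\omega_k(x)\Id_{\{r>p\}}\big].
\]
If $r<q$, then $\phi_{k+1}>r$, so $\omega_k(\phi)=\mu(r-p)$. If $r>p$, then $r>x_{k-1}$, so $\omega_k(x)=\mu(q-r)$. The expression therefore vanishes unless $p<q$. In that case it equals $w$ at $r=p$, equals $-w$ at $r=q$, and vanishes in between. In all cases it is
\[
w\,\Id_{\{p\leq r<q\}}-w\,\Id_{\{p\leq r-1<q\}}.
\]
Hence $a_k^{(1)}\nabla_k\Gamma-b_k=-\dv_k\xi_k^{(1)}$, where
\[
\xi_k^{(1)}(x)=w\,a^{(1)}_k(x)\int\frac{\Id_{\{\phi\geq x,\ \phi_k=x_k\}}}{\omega_k(\phi)}\,\fn(d\phi).
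\]
Summing over $k$ and using (\ref{eqSumRule}) gives the claim.

\emph{The case $i=2$.} Identify $x$ with the set of cells $\{(l,k):l\leq x_k\}$, whose boundary is a staircase. A right jump adds one cell. In these terms:
\begin{itemize}
\item $\nabla_k\Gamma(x)$ is the $\fn$-measure of the sets that contain $x$ but not the added cell;
\item $\E_za_0^{(i)}$ is the $\fn$-integral of the rate of adding one fixed cell;
\item $\sum_k\dv_k\xi_k$ is a sum over addable and removable cells.
\end{itemize}
So (\ref{eqStream}) is a statement about staircases, and it is homogeneous in $\fn$.

Now reflect by $(l,k)\mapsto(-k,-l)$, which exchanges particles and holes. This preserves inclusion and confinement. It preserves the weight ratios, which depend only on the change in the number of corners. It turns the rate $w^{-s}$ into $w^{s'-1}$, that is, $A^{(1)}$ into $A^{(2)}/w$.

The measure $\fn$ is invariant under translations of $\Z^2$. Seen from a corner, its horizontal and vertical runs are independent and geometric, with ratios $z$ and $\tilde z=w/N(z)$. These satisfy the symmetric relation $w(1-z)(1-\tilde z)=z\tilde z$. The image of $\fn$ is thus a multiple of the measure with parameter $\tilde z$. The case $i=2$ follows from the case $i=1$ at that parameter.
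\end{proof}

We now fix $\nu_0$ large enough for Lemma~\ref{LemMono} and for the next proposition.

\begin{prop}\label{PropUpper}
For $s<t$ and any weight $A$ up to time $s$,
\[
\E\big[A\,\Gamma(x(Tt))\big]-\E\big[A\,\Gamma(x(Ts))\big]\leq VT(t-s)\,\E A .
\]
\end{prop}
\begin{proof}
For fixed $T$ the wedge process is confined. The mean number of $k$ with $x_k(\tau)-y_k\geq x_0(\tau)-d$ is $\Or(1+d)$, locally uniformly in $\tau$. So Dynkin's formula passes from finite windows to $\Gamma$, and the sums below converge absolutely. By (\ref{eqGen}), (\ref{eqIBP}) and (\ref{eqStream}),
\[
\int f_\tau\,\cG\Gamma\,d\fm=V\,\E A-\sum_k\int\big(\alpha_1\xi_k^{(1)}+\alpha_2\xi_k^{(2)}\big)\nabla_kf_\tau\,d\fm+\int f_\tau\,(L^{\rm rev}+\nu B)\Gamma\,d\fm .
\]
Put $O=\sum_k\int\nabla_kf_\tau\,\nabla_k\Gamma\,d\fm$. Both $f_\tau$ and $\Gamma$ are increasing, so every jump contributes to their Dirichlet form with the same sign. The last term is therefore at most $-c\nu O$, while the middle one is at most $CO$. Take $\nu_0\geq C/c$. For TASEP there is no $B$, and the two terms are $c_0O$ and $-c_0O$.
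\end{proof}

\subsection{Approximate duality for the smoothed maximum}
Fix $b$ and a final time $t$. The dual process $\varphi_r$ is independent of $x$ and has increments $\sigma s_k$, with $s_k=\pm1$. Its generator $\widetilde L$ has three parts.
\begin{itemize}
\item Local minima rise by $2\sigma$ at rate $p=2\sigma\lambda_*/(e^{2\beta\sigma}-1)$. Local maxima fall by $2\sigma$ at rate $pe^{2\beta\sigma}$.
\item The whole function rises at speed $V+\sigma^2\lambda_*$.
\item At rate $|V'|$, $\varphi$ is replaced by $\varphi(\cdot-\iota)$, where $\iota=\operatorname{sgn}V'$.
\end{itemize}
We start it with i.i.d.\ symmetric signs $s_k$, a law which is stationary. Its mean velocity is then $V$. We rescale it in the frame of $\fh$,
\[
\fp_r(u)=\e\left(\varphi_{Tr}\big(-V'T(t-r)+2\sigma^{-2}\e^{-2}u\big)+VT(t-r)\right),
\]
and fix the additive constant by $\fp_0(0)=0$. Thus $\E\fp_r(u)=0$.

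With $\Delta$ the discrete Laplacian, one checks G\"artner's identity
\begin{equation}\label{eqGartner}
\widetilde Le^{\beta\varphi(k)}=(D\Delta+c_\beta+\beta V)\,e^{\beta\varphi}(k)+|V'|\big(e^{\beta\varphi(k-\iota)}-e^{\beta\varphi(k)}\big),
\end{equation}
where
\begin{align*}
D&=\frac{\sigma\lambda_*}{\sinh(\beta\sigma)}=\frac{\lambda_*}\beta\big(1+\Or(\beta^2)\big),\\
c_\beta&=\beta\sigma^2\lambda_*-2\sigma\lambda_*\tanh\frac{\beta\sigma}2=\frac{\lambda_*\sigma^4\beta^3}{12}+\Or(\beta^5).
\end{align*}

We also need a reversible generator $S$ that acts on positions as the Laplacian. Particle $k$ moves one step right at rate $\mathsf s(g_k,g_{k+1})$ and one step left at rate $\mathsf s(g_{k+1},g_k)$, where
\[
\mathsf s(g,g')=\frac1{\mu(g)\mu(g')}\sum_{i=0}^g\mu(i)\,\mu(g+g'-i)\,(g+g'-2i).
\]
The terms are antisymmetric under $i\mapsto g+g'-i$. It follows that $\mathsf s\geq0$, that $S$ is reversible, and that $Sx_k=g_{k+1}-g_k$. The total rate ${\cal A}_k$ of particle $k$ has mean $2\,\E_z[g_0(g_0-g_1)]=2\sigma^2$. Write
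\[
{\cal E}(f,G)=\sum_k\int\mathsf s(g_k,g_{k+1})\,\nabla_kf\,\nabla_kG\,d\fm .
\]

\begin{prop}\label{PropDuality}
Let $s<t$ and let $A$ be a weight up to time $s$. Let $\widetilde A$ be a $[0,1]$-valued function of $\fp_0$, and let $F$ have bounded first three derivatives. Then, as $T\to\infty$,
\begin{multline}\label{eqApprox}
\E\big[A\widetilde A\,F(M_b(\fh_t,\fp_0))\big]-\E\big[A\widetilde A\,F(M_b(\fh_s,\fp_{t-s}))\big]\\
=D\int_{Ts}^{Tt}\E\big[\widetilde A\;{\cal E}(f_\tau,F(M_b))\big]\,d\tau+o(1).
\end{multline}
In the integrand, $M_b$ is a function of $x$, with the dual process taken at time $Tt-\tau$.
\end{prop}
\begin{proof}
Put $W=h+\varphi$ and $Z=\sum_{|k|\leq n}e^{\beta W(k)}$. Let $\pi_k=e^{\beta W(k)}/Z$ for $|k|\leq n$, and $\pi_k=0$ otherwise. Then $G:=F(M_b)=\Phi(\log Z)$, where $\Phi$ has bounded first three derivatives. By Dynkin's formula, the left side of (\ref{eqApprox}) is the time integral of $\E[A\widetilde A\,(\cG-\widetilde L)G]$. The time interval has length $\Or(\e^{-3})$ and $\int f\,SG\,d\fm=-{\cal E}(f,G)$. It therefore suffices to prove, uniformly in $\tau$,
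\begin{equation}\label{eqGoal}
\E\big[A\widetilde A\,(\cG+DS-\widetilde L)G\big]=o(\e^3).
\end{equation}
Fix a small $\delta>0$ and write $\Or^*(\e^q)$ for $\Or(\e^{q-C\delta})$. Constants in this proof may depend on $b$ and $F$.

\smallskip\emph{1st step: typical configurations.} Let $v_k=\gamma(g_k)-z$ and $\widetilde{\cal A}_k=4\sigma^2\Id_{\{s_k\neq s_{k+1}\}}$. Call $(x,\varphi)$ typical if the following two conditions hold.
\begin{itemize}
\item On each interval $I\subset[-2n,2n]$ with $|I|\leq\e^{-2}$, the sums of $g_k-m$, $v_k$, $s_k$, ${\cal A}_k-2\sigma^2$ and $\widetilde{\cal A}_k-2\sigma^2$ are at most $\e^{-\delta}|I|^{1/2}$ in absolute value.
\item $W(k)\leq W(0)-\e^{-4}$ for $n/2\leq|k|\leq2n$.
\end{itemize}
These fail with probability $\Or(\e^q)$ for every $q$. For the first, write each function of the gaps as a difference of increasing functions of polynomial growth. Then use the sandwich and moment bounds for sums of one-dependent variables. For the second, use the initial slopes, which are of order $\e$, and the fact that displacements are $\Or(\e^{-3})$ in every $L^q$.

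Every integrand below has $L^2$ norm bounded by a power of $1/\e$, so atypical configurations can be discarded. This is also true in integrals against $\nabla_kf_\tau\,d\fm$. There we use $\nabla_kf_\tau(x)\leq f_\tau(x+1_k)$ when $x+1_k$ is atypical.

On typical configurations the terms from the ends of the window are negligible. Moreover $\beta W$ varies by $\Or(1)$ on intervals of length $\e^{-2+2\delta}$, so
\begin{equation}\label{eqDeloc}
\sum_k\pi_k^2\leq\max_k\pi_k=\Or^*(\e^2).
\end{equation}

\smallskip\emph{2nd step: linearization.} A move that multiplies $Z$ by $1+\theta$ changes $G$ by $\Phi'\theta+\frac12(\Phi''-\Phi')\theta^2$, up to third order terms. If $W(k)$ jumps by $d$, then $\theta=(e^{\beta d}-1)\pi_k$.

The jumps of $\cG$ have exponential tails, so their nonlinear terms are $\Or(\beta^2\sum_k\pi_k^2)=\Or^*(\e^4)$. The nonlinear terms of $DS$, minus those of the flips of $\widetilde L$, are
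\[
\tfrac12(\Phi''-\Phi')\,D\beta^2\sum_k\pi_k^2\,\big({\cal A}_k-\widetilde{\cal A}_k\big)+\Or^*(\e^4).
\]
On blocks of length $\e^{-1}$, $\pi_k$ is constant up to a factor $1+\Or^*(\e^{1/2})$, and the average of ${\cal A}_k-\widetilde{\cal A}_k$ is $\Or^*(\e^{1/2})$. So this expression is $\Or^*(\e^{7/2})$.

For the shift, $\theta=\pm\beta\sigma\sum_k\pi_ks_{k'}+\Or(\beta^2)$, where $k'=k$ if $\iota=1$ and $k'=k+1$ if $\iota=-1$. Fix $x$ and average over i.i.d.\ signs. For $k\neq l$, the mixed second difference of $\pi_k\pi_l$ in $s_{k'}$ and $s_{l'}$ is $\Or(\beta^2\pi_k\pi_l)$. Hence $\E(\sum_k\pi_ks_{k'})^2\leq\E\sum_k\pi_k^2+C\beta^2$. The nonlinear term of the shift thus has mean absolute value $\Or^*(\e^4)$.

For the linear terms we use (\ref{eqGartner}) and sum by parts. Up to errors $\Or^*(\e^{7/2})$ in $L^1$,
\begin{equation}\label{eqLinear}
(\cG+DS-\widetilde L)G=\sum_{|k|\leq n}\Theta_k\,r_k,\qquad\Theta_k=\frac{\Phi'(\log Z)}{Z}\,e^{\beta(h(k-1)+\varphi(k))},
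\end{equation}
where
\[
r_k=e^{-\beta h(k-1)}\Big[(\cG+DS-D\Delta-c_\beta-\beta V)\,e^{\beta h}(k)-|V'|\big(e^{\beta h(k+\iota)}-e^{\beta h(k)}\big)\Big].
\]
The function $r_k$ depends only on $(g_k,g_{k+1})$. Since $Sh=\Delta h$, its terms of order one cancel, and
\begin{equation}\label{eqSize}
|r_0|\leq C\beta\,(1+g_0+g_1)^Ce^{C\beta(g_0+g_1)}.
\end{equation}

\smallskip\emph{3rd step: the mean of $r_0$.} Let $\zeta=ze^\vartheta$ and $\Lambda=\E_\zeta e^{\beta(g_0-m)}=e^\Upsilon$, so that $\Upsilon=\int_\vartheta^{\vartheta+\beta}(m(ze^\theta)-m)\,d\theta$. By (\ref{eqDiv}) and (\ref{eqV}),
\[
\E_\zeta\big[\cG_0\,e^{\beta(g_0-m)}\big]=\E_\zeta\big[e^{\beta(g_0-m)}(\psi(g_0)-\psi(g_1))\big]=\Lambda\int_\vartheta^{\vartheta+\beta}V(ze^\theta)\,d\theta .
\]
The reversible generator $S$ contributes zero. Therefore
\[
\frac{\E_\zeta r_0}\Lambda=\int_\vartheta^{\vartheta+\beta}\big(V(ze^\theta)-V\big)\,d\theta-2D(\cosh\Upsilon-1)-c_\beta-|V'|\big(e^{\iota\Upsilon}-1\big).
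\]
Put $\bar\vartheta=\vartheta+\beta/2$. Up to errors $\Or(\beta(|\vartheta|+\beta)^3)$, the four terms on the right are
\[
V'\Upsilon+\lambda_*\sigma^4\Big(\beta\bar\vartheta^2+\frac{\beta^3}{12}\Big),\qquad-\lambda_*\sigma^4\beta\bar\vartheta^2,\qquad-\frac{\lambda_*\sigma^4\beta^3}{12},\qquad-V'\Upsilon .
\]
They cancel, and the estimate also holds for small complex $\vartheta$. By Cauchy's formula, the Taylor coefficients $e_i$ of $\zeta\mapsto\E_\zeta r_0$ at $z$ satisfy $|e_i|\leq C\beta^{4-i}$ for $i=0,1,2$.

There is a function $r'(g_0,g_1)$ that obeys (\ref{eqSize}) and satisfies
\begin{equation}\label{eqDivide}
\E_\zeta r_0=\sum_{i=0}^2e_i(\zeta-z)^i+(\zeta-z)^3\,\E_\zeta r' .
\end{equation}
To see this, subtract the Taylor polynomial from $\E_\zeta r_0$ and multiply by $N(\zeta)^2$. The result is a power series $\sum_la_l\zeta^l$ with a triple zero at $z$ and with $|a_l|\leq C\beta(1+l)^Ce^{C\beta l}$. Division by $\zeta-z$ replaces $a_l$ by $\sum_{l'>l}a_{l'}z^{l'-l-1}$, which preserves this bound. After three divisions, set $r'=a_l/\sum_{i=0}^l\mu(i)\mu(l-i)$ on $\{g_0+g_1=l\}$.

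\smallskip\emph{4th step: writing $r_0$ as a divergence.} Let $Q_{i,\ell}$ be the product of the averages of $v$ over the $i$ blocks $(1+(p-1)\ell,\,1+p\ell]$, $p=1,\dots,i$. Set
\[
U_\ell=e_0+e_1Q_{1,\ell}+e_2Q_{2,\ell}+r'Q_{3,\ell}.
\]
By (\ref{eqDivide}), $r_0-U_1$ has mean zero for every $\zeta$. It thus has mean zero on each set $\{g_0+\dots+g_4=l\}$. Such a set has polynomial size, has comparable weights, and is connected by moves of the particles $0,\dots,3$. Taking a flow on a spanning tree, we can write $r_0-U_1=\sum_{l=0}^3\dv_l\xi_l$, with $\xi_l=\Or^*(\e)$ on typical configurations.

To pass from $Q_{i,\ell}$ to $Q_{i,2\ell}$, change one factor at a time, starting with the last. The change in the $p$-th factor is a combination of the differences $v_l-v_{l+1}=\dv_la^{(2)}_l$, with coefficients at most $1$ in absolute value and $1+(p-1)\ell<l<1+2p\ell$. The other factors, and $r'$, do not depend on $x_l$ for these $l$. So $U_\ell-U_{2\ell}$ is a sum of divergences. For $\ell\leq\e^{-2}/2$ and typical configurations, the bounds on the corresponding flows add up to at most
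\[
C\ell\,\big(|e_1|+|e_2|\,\e^{-\delta}\ell^{-1/2}+|r'|\,\e^{-2\delta}\ell^{-1}\big)=\Or^*(\e).
\]
At the last dyadic scale, $\ell\asymp\e^{-2}$, we have $U_\ell=\Or^*(\e^4)$. Translating, we have shown that on typical configurations
\begin{equation}\label{eqFlow}
r_k=\Or^*(\e^4)+\sum_{l\geq k}\dv_l\xi_{k,l},\qquad|\xi_{k,l}|\leq\bar\xi_{l-k},\qquad\sum_l\bar\xi_l=\Or^*(\e),
\end{equation}
where the $\bar\xi_l$ are deterministic.

\smallskip\emph{5th step: integration by parts.} For $l\geq k$, moving particle $l$ changes $\Theta_k$ only through $Z$. So $|\Theta_k|\leq C\pi_k$ and $|\nabla_l\Theta_k|\leq C\beta\pi_k\pi_l$. By (\ref{eqIBP}),
\[
\int f_\tau\Theta_k\,\dv_l\xi_{k,l}\,d\fm=\int\xi_{k,l}\,\big[\Theta_k(x+1_l)\,\nabla_lf_\tau+f_\tau\,\nabla_l\Theta_k\big]\,d\fm .
\]
By (\ref{eqDeloc}) and (\ref{eqFlow}), $\sum_k\pi_k\bar\xi_{l-k}=\Or^*(\e^3)$ for each $l$. The first terms therefore sum to $\Or^*(\e^4)$, by (\ref{eqL1}). So do the second terms, since $\beta\sum_l\pi_l=b\e$. With (\ref{eqLinear}) and $\delta$ small, this proves (\ref{eqGoal}).
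\end{proof}

\subsection{Identification of the limit}
Let $O_b$ be the first term on the right of (\ref{eqApprox}) for $F(y)=y$ and $\widetilde A=1$. Since $f_\tau$ and $M_b$ are increasing, $O_b\geq0$. Since $\E\fp_r(0)=0$ and the increments of the dual process are stationary,
\begin{equation}\label{eqOb}
O_b=\E\big[A\,M_b(\fh_t,\fp)\big]-\E\big[A\,M_b(\fh_s,\fp)\big]+o(1).
\end{equation}
For general $F$ and $\widetilde A$, we have $|\nabla_kF(M_b)|\leq\|F'\|_\infty\nabla_kM_b$. So the right side of (\ref{eqApprox}) is at most $\|F'\|_\infty O_b+o(1)$ in absolute value.

\begin{lem}\label{LemVanish}
For each $t$, $\E|\fh_t(0)|$ is bounded in $T$. Moreover, for $b\geq2$,
\begin{equation}\label{eqVanish}
\limsup_{T\to\infty}O_b\leq Cb^{-1}\log b,\qquad\text{and}\qquad\E M(\fh_t,\fp)-\E M(\fh_0,\fp)\to0 .
\end{equation}
\end{lem}
\begin{proof}
Take $A=1$, $s=0$ and $b=1$ in (\ref{eqOb}). Then $\E M_1(\fh_t,\fp)\geq-C$. With (\ref{eqMzero}) and (\ref{eqSoft}) this gives $\E\fh_t(0)\geq-C\log(2+\E|\fh_t(0)|)$. Since $\fh_t(0)\leq Y$, the first claim follows.

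Let $\mathfrak q$ be the rescaled walk $-(y_k-mk)$, with $\mathfrak q(0)=0$. Proposition~\ref{PropUpper} says that $\E[A\,M(\fh_t,\mathfrak q)]\leq\E[A\,M(\fh_s,\mathfrak q)]$. Both $\mathfrak q$ and $\fp$ converge to $\cB$ in the norm $\|\phi\|=\sup_u|\phi(u)|/(1+|u|)$. By (\ref{eqLoc}), replacing one by the other changes $M$ by at most $(1+R)\|\fp-\mathfrak q\|$. Under a suitable coupling this tends to zero in $L^1$. Hence
\[
\E\big[A\,M(\fh_t,\fp)\big]-\E\big[A\,M(\fh_s,\fp)\big]\leq o(1).
\]
By (\ref{eqOb}) and (\ref{eqSoft}), the left side differs from $O_b\geq0$ by at most $Cb^{-1}\log b+o(1)$. Both statements in (\ref{eqVanish}) follow.
\end{proof}

\begin{prop}\label{PropWedge}
The wedge process converges to the KPZ fixed point started from $\cB(u)-2a|u|+{\rm Exp}(2a)$.
\end{prop}
\begin{proof}
For TASEP this follows from Theorem~\ref{ThmTASEP} and (\ref{eqInv}). For $L+\nu B$, tightness follows from Lemmas~\ref{LemEnvelope} and~\ref{LemVanish}. We identify the limit by induction on the number of times, starting from time $0$.

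Suppose the joint limit is known at some times, the last of which is $s$. Let $t>s$, and let $A$ be a weight built from those times. Take $\widetilde A$ continuous and depending on finitely many values of $\fp_0$, and take $F$ bounded. By Proposition~\ref{PropDuality}, (\ref{eqVanish}) and (\ref{eqSoft}), each of the two models satisfies
\begin{equation}\label{eqBoth}
\limsup_{T\to\infty}\Big|\E\big[A\widetilde A\,F(M(\fh_t,\fp_0))\big]-\E\big[A\widetilde A\,F(M(\fh_s,\fp_{t-s}))\big]\Big|\leq Cb^{-1}\log b .
\end{equation}

The two dual processes have the same flip rates, because $\sigma$ and $\lambda_*$ agree. In the moving frames they differ only by the fluctuation of the number of shifts. This is $\Or(T^{1/2})$, hence $o(\e^{-2})$. By the induction hypothesis, (\ref{eqLoc}) and the modulus of continuity, the second expectations in (\ref{eqBoth}) differ by $o(1)$ between the two models. The first expectations do not depend on $b$. Letting $b\to\infty$, we see that they too differ by $o(1)$.

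Let $\mathfrak g$ be a subsequential limit for $L+\nu B$, and $\fh^*$ the limit for TASEP. Since $\widetilde A$ is arbitrary, for $\cB$-almost every path $\phi$,
\begin{equation}\label{eqIdent}
\E\big[A\,F(M(\mathfrak g_t,\phi))\big]=\E\big[A\,F(M(\fh^*_t,\phi))\big].
\end{equation}
By (\ref{eqEnv}), both sides are continuous in $\|\phi\|$. The law of $\cB$ has full support among the continuous functions with $\phi(0)=0$ and $\phi(u)=o(|u|)$. So (\ref{eqIdent}) holds for all of them. Translating $F$ removes the condition $\phi(0)=0$.

Take $\phi(u)=\max\{-l,\max_i(-y_i-l|u-u_i|)\}$ and let $l\to\infty$. Then $M(\mathfrak g_t,\phi)\to\max_i(\mathfrak g_t(u_i)-y_i)$. So the joint distribution functions of $\mathfrak g_t$ and $\fh_t^*$, weighted by $A$, agree. The weights determine the law at the earlier times, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMono}]
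We first show that $\fh_t(u)$ is uniformly integrable for the wedge process. Let $\fh^*$ be its limit. By (\ref{eqFP}) and Proposition~\ref{PropKnown}(a) and (b), $\E M(\fh_t^*,\cB)=\E M(\fh_0^*,\cB)$. With (\ref{eqVanish}), this shows that $M(\fh_t,\fp)$ converges both in law and in mean value. It is bounded above by $2Y$, so it is uniformly integrable. By (\ref{eqMzero}) and (\ref{eqEnv}), so is $\fh_t(u)$.

Let $\fh^a$ be the wedge process minus its initial value $\fh_0(0)$, and let $\fh^0$ be the process started from $\Pb_z$. By Lemma~\ref{LemMono} we can couple them so that $\fh^a\leq\fh^0$ at all times. By stationarity, $\E\fh^0_t(u)=0$. Hence
\[
\lim_{T\to\infty}\E\big|\fh^0_t(u)-\fh^a_t(u)\big|=-\E\sup_v\{\cB(v)-2a|v|+{\cal L}(v,0;u,t)\}.
\]
As $a\downarrow0$, the supremum increases to the KPZ fixed point started from $\cB$, which has mean zero. So the right side tends to zero, and the finite-dimensional distributions of $\fh^0$ converge. Each $\fh_t^0$ is tight in ${\cal C}(\R)$, since its increments are those of a random walk.
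\end{proof}

\section{Proof of Theorem~\ref{ThmMain}}\label{SectVitali}
Tightness again follows from stationarity, so it suffices to consider characteristic functions. Fix $0=t_0\leq t_1\leq\dots\leq t_p$, positions $u_i$, and real numbers $\theta_i$.

Consider the system whose gaps are periodic with period $T^2$, started from $x_0=0$ and i.i.d.\ gaps with parameter $z$. Call this law $\Pb^{\rm per}$. By (\ref{eqDiv}) it is stationary for the gaps. For the generator $L+\nu B$ with $\nu\geq0$, put
\[
\Psi_T(\nu)=\E^{\rm per}\exp\Big({\rm i}\sum_{i=0}^p\theta_i\,\fh_{t_i}(u_i)\Big).
\]
Only labels of size $\Or(T)$ are observed, and influence spreads at finite speed in the labels. So for each fixed $\nu\geq0$, $\Psi_T(\nu)$ differs by $o(1)$ from the same quantity on $\Z$.

For $\theta\in\R$, let ${\cal H}_\theta$ be the Hilbert space of functions $G$ that are multiplied by $e^{{\rm i}\theta}$ when all particles move one step right, with norm $\|G\|^2=\E^{\rm per}|G|^2$. Both $L$ and $B$ are bounded operators on ${\cal H}_\theta$, and $B$ is self-adjoint. Let ${\cal D}(G)=\sum_k\|\nabla_kG\|^2$, where the sum is over one period. The function $|G|^2$ depends only on the gaps, so stationarity and Assumption~B give
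\[
-\operatorname{Re}\langle G,LG\rangle=\tfrac12\,\E^{\rm per}\sum_{x'}{\rm rate}(x\to x')\,|G(x')-G(x)|^2\geq c\,{\cal D}(G).
\]
Write a jump of length $d$ as $d$ unit steps and use the Cauchy--Schwarz inequality. The weights $\omega_k$ are comparable and $\sum_dd^2\kappa^d<\infty$, so
\[
0\leq-\langle G,BG\rangle\leq C\,{\cal D}(G).
\]
The constants do not depend on $T$ or $\theta$. Hence $e^{\tau(L+\nu B)}$ is a contraction on every ${\cal H}_\theta$, for all \emph{complex} $\nu$ with $\operatorname{Re}\nu>-c/C$.

Multiplication by $e^{{\rm i}\theta'x_k}$ is an isometry from ${\cal H}_\theta$ to ${\cal H}_{\theta+\theta'}$. By the Markov property, $\Psi_T(\nu)$ is, up to a fixed phase, a matrix element between unit vectors of a product of such isometries and such contractions. Thus $\Psi_T$ extends analytically to the half-plane $\operatorname{Re}\nu>-c/C$, and $|\Psi_T|\leq1$ there.

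By Theorem~\ref{ThmMono}, for every real $\nu\geq\nu_0$, $\Psi_T(\nu)$ converges to the characteristic function of the KPZ fixed point. This limit does not depend on $\nu$. By Vitali's theorem, $\Psi_T$ converges to the same constant on the whole half-plane. Taking $\nu=0$ ends the proof.\qed

\appendix
\section{Known results on TASEP and the KPZ fixed point}\label{AppKnown}
The following is proved in~\cite{MQR21} for $\rho=1/2$ and in~\cite{ACH24} for every density. The variational form (\ref{eqFP}) of the limit is established in~\cite{NQR20}.

\begin{thm}\label{ThmTASEP}
Consider TASEP with the scaling (\ref{eqRescH}) around a density $\rho\in(0,1)$. Suppose that $\mathfrak H_0$ converges locally uniformly to a continuous function $\fh_0^*$, and that $|\mathfrak H_0(u)|\leq C(1+|u|)$ uniformly in $T$. Then $\mathfrak H$ converges to the KPZ fixed point started from $\fh^*_0$.
\end{thm}

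By conditioning, this also applies to random initial data that converge in law and have a tight constant $C$.

\begin{prop}\label{PropKnown}
(a) The process $v\mapsto{\cal L}(v,0;u,1)$ has the law of ${\cal A}_2(v)-(v-u)^2$. The field ${\cal L}(v,0;u,t)$ is symmetric in law under exchanging $u$ and $v$, and under reflection of space. Almost surely, ${\cal L}(v,0;u,t)+(v-u)^2/t$ grows sublinearly in $v$, locally uniformly in $u$.\\
(b) If $\fh_0^*=\cB$, then $\fh_t^*-\fh^*_t(0)$ has the law of $\cB$. Moreover $t^{-1/3}\fh_t^*(0)$ has the Baik--Rains distribution, whose mean is zero.\\
(c) $\Pb(\max_v\{{\cal A}_2(v)-v^2\}\leq s)=F_{\rm GOE}(2^{2/3}s)$, and ${\cal A}_2$ is stationary.
\end{prop}
Part (a) is in~\cite{DOV22}, part (b) in~\cite{MQR21,BR00,FS06}, and part (c) in~\cite{Jo03}.

\begin{thebibliography}{99}
\bibitem{ACH24} A.~Aggarwal, I.~Corwin and M.~Hegde, \emph{KPZ fixed point convergence of the ASEP and stochastic six-vertex models}, arXiv:2412.18117.
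\bibitem{BR00} J.~Baik and E.M.~Rains, \emph{Limiting distributions for a polynuclear growth model with external sources}, J. Stat. Phys. 100 (2000).
\bibitem{CP15} E.~Cator and L.~Pimentel, \emph{On the local fluctuations of last-passage percolation models}, Stoch. Proc. Appl. 125 (2015).
\bibitem{DOV22} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag, \emph{The directed landscape}, Acta Math. 229 (2022).
\bibitem{DZ24} D.~Dauvergne and L.~Zhang, \emph{Characterization of the directed landscape from the KPZ fixed point}, arXiv:2412.13032.
\bibitem{DPPP12} A.E.~Derbyshev, S.S.~Poghosyan, A.M.~Povolotsky and V.B.~Priezzhev, \emph{The totally asymmetric exclusion process with generalized update}, J. Stat. Mech. (2012).
\bibitem{EJS20} E.~Emrah, C.~Janjigian and T.~Sepp\"al\"ainen, \emph{Right-tail moderate deviations in the exponential last-passage percolation}, preprint (2020).
\bibitem{FO18} P.L.~Ferrari and A.~Occelli, \emph{Universality of the GOE Tracy-Widom distribution for TASEP with arbitrary particle density}, Electron. J. Probab. 23 (2018).
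\bibitem{FS06} P.L.~Ferrari and H.~Spohn, \emph{Scaling limit for the space-time covariance of the stationary totally asymmetric simple exclusion process}, Comm. Math. Phys. 265 (2006).
\bibitem{Ga88} J.~G\"artner, \emph{Convergence towards Burgers' equation and propagation of chaos for weakly asymmetric exclusion processes}, Stoch. Proc. Appl. 27 (1988).
\bibitem{GJ14} P.~Gon\c{c}alves and M.~Jara, \emph{Nonlinear fluctuations of weakly asymmetric interacting particle systems}, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{GJS15} P.~Gon\c{c}alves, M.~Jara and S.~Sethuraman, \emph{A stochastic Burgers equation from a class of microscopic interactions}, Ann. Probab. 43 (2015).
\bibitem{GJS17} P.~Gon\c{c}alves, M.~Jara and M.~Simon, \emph{Second order Boltzmann--Gibbs principle for polynomial functions and applications}, J. Stat. Phys. 166 (2017).
\bibitem{HKPS01} J.S.~Hager, J.~Krug, V.~Popkov and G.M.~Sch\"utz, \emph{Minimal current phase and universal boundary layers in driven diffusive systems}, Phys. Rev. E 63 (2001).
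\bibitem{Jo03} K.~Johansson, \emph{Discrete polynuclear growth and determinantal processes}, Comm. Math. Phys. 242 (2003).
\bibitem{KLS84} S.~Katz, J.L.~Lebowitz and H.~Spohn, \emph{Nonequilibrium steady states of stochastic lattice gas models of fast ionic conductors}, J. Stat. Phys. 34 (1984).
\bibitem{KMH92} J.~Krug, P.~Meakin and T.~Halpin-Healy, \emph{Amplitude universality for driven interfaces and directed polymers in random media}, Phys. Rev. A 45 (1992).
\bibitem{LS22} B.~Landon and P.~Sosoe, \emph{Upper tail bounds for stationary KPZ models}, arXiv:2208.01507.
\bibitem{MQR21} K.~Matetski, J.~Quastel and D.~Remenik, \emph{The KPZ fixed point}, Acta Math. 227 (2021).
\bibitem{NQR20} M.~Nica, J.~Quastel and D.~Remenik, \emph{One-sided reflected Brownian motions and the KPZ fixed point}, Forum Math. Sigma 8 (2020).
\bibitem{PS02} M.~Pr\"ahofer and H.~Spohn, \emph{Current fluctuations for the totally asymmetric simple exclusion process}, in: In and out of equilibrium, Birkh\"auser (2002).
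\bibitem{QS23} J.~Quastel and S.~Sarkar, \emph{Convergence of exclusion processes and the KPZ equation to the KPZ fixed point}, J. Amer. Math. Soc. 36 (2023).
\bibitem{QV13} J.~Quastel and B.~Valk\'o, \emph{Diffusivity of lattice gases}, Arch. Ration. Mech. Anal. 210 (2013).
\bibitem{Ra00} E.M.~Rains, \emph{A mean identity for longest increasing subsequence problems}, preprint (2000).
\end{thebibliography}

\end{document}
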